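\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\BR}{\mathbb{R}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BH}{\mathbb{H}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Epi}{\operatorname{Epi}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\rot}{\operatorname{rot}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\PS}{\mathcal{PS}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
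\newtheorem{defn}[prop]{Definition}
\newtheorem{rem}[prop]{Remark}
\newtheorem{prob}[prop]{Problem}

\begin{document}

\title[The dynamics of $\Aut(F_n)$ on real representations]
{The dynamics of $\Aut(F_n)$ on representations in $\SL_2(\BR)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove Lubotzky's dynamical decomposition conjecture for $\SL_2(\BR)$: for $n\ge3$, every representation of $F_n$ outside a countable union of hypersurfaces is redundant or primitive stable. For this group, the ergodicity theorem of Gelander and Minsky therefore extends to the complement of the primitive stable representations. We also determine all the primitive stable representations, and deduce that $\Aut(F_n)$ is ergodic on the representations with dense image if and only if $n$ is odd.
\end{abstract}

\section{A short introduction}

Let $G$ be a simple Lie group over a local field and let $n\ge3$. The group $\Aut(F_n)$ acts on $\Hom(F_n,G)\cong G^n$ by precomposition, preserving Haar measure. For $G=\SL_2(\BR)$ or $\SL_2(\BC)$, two disjoint open invariant sets with opposite dynamics are known.

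\begin{defn}
A representation is \emph{redundant} if some proper free factor of $F_n$ has dense image. It is \emph{primitive stable} if an orbit map from the Cayley graph of $F_n$ to hyperbolic space sends the axes of all primitive elements to quasi-geodesics with uniform constants. We write $\cR_n$ and $\PS_n$ for these two sets.
\end{defn}

Gelander and Minsky \cite{GM} proved that the action on $\cR_n$ is ergodic and minimal, for a large class of simple groups. Minsky \cite{Min} proved that $\Out(F_n)$ acts properly discontinuously on the conjugacy classes in $\PS_n$, and that $\PS_n$ can contain representations with dense image. Lubotzky \cite{Lub} conjectured that almost every representation belongs to one of the two sets. This is Problem 7.1 of \cite{GM}, and Gelander's survey \cite{Gel} lists it as open even for $\SL_2(\BR)$.

More is known over other fields and for compact groups. For $\SL_2$ over a nonarchimedean field of characteristic other than $2$, almost every dense representation is redundant by Glasner \cite{Gla}; see \cite{GL} for a recent pointwise version. For compact groups and large $n$, orbit closures and invariant measures are classified in \cite{CDM,AG}. For $\SL_2(\BR)$, the closest results are Goldman's description of the action for $n=2$ \cite{Gol2}, and Nair's theorem \cite{Nair} that the holonomy of a hyperbolic surface with one cone point of angle less than $\pi$ is primitive stable. McShane \cite{McS2} studied cone angles up to $2\pi$ on a sphere with three cusps.

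In this paper we prove the conjecture for $\SL_2(\BR)$ and all $n\ge3$. Our methods are two-dimensional, and the conjecture for $\SL_2(\BC)$ remains open.

\section{Statement of the main results}

Let
$$
\cZ=\{\rho:\ |\tr\rho(w)|=2\text{ for some }w\in F_n\setminus\{1\}\}.
$$
Schottky (that is, faithful and convex cocompact) representations lie outside $\cZ$. Hence $\cZ$ is a countable union of proper real algebraic subsets, and has measure zero.

\begin{thm}\label{thm1}
Let $n\ge3$ and $G=\SL_2(\BR)$ or $\PSL_2(\BR)$. Every representation outside $\cZ$ is redundant or primitive stable. In particular, $\Aut(F_n)$ acts ergodically on $\Hom(F_n,G)\setminus\PS_n$.
\end{thm}

Density and primitive stability are unaffected by projecting to $\PSL_2(\BR)$, so from now on $G=\PSL_2(\BR)$. Its universal cover $\tilde G$ acts on the universal cover $\BR$ of the circle $S^1=\BR/\mathbb Z$. Let $\rot:\tilde G\to\BR$ be the translation number.

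For $n=2g$, identify $F_n$ with the fundamental group of a compact oriented surface $S$ of genus $g$ with one boundary curve $c$. Since $c$ is a product of commutators, $\tilde\rho(c)$ is the same for all lifts $\tilde\rho:F_n\to\tilde G$ of $\rho$. Put
$$
\Omega=\{\rho:\ \rot\tilde\rho(c)>2g-2\},\qquad \cC_n=\Aut(F_n)\cdot\Omega .
$$
For odd $n$ put $\cC_n=\emptyset$. The holonomy of a hyperbolic surface of genus $g$ with one cone point of angle $\theta$ has $\rot\tilde\rho(c)=2g-1-\theta/2\pi$, by \eqref{eq:PH} below. It thus belongs to the open set $\Omega$ exactly when $\theta<2\pi$.

\begin{thm}\label{thm2}
Let $n\ge3$. A representation $F_n\to\PSL_2(\BR)$ is primitive stable if and only if it is Schottky or belongs to $\cC_n$.
\end{thm}

In particular, Nair's theorem holds for all cone angles less than $2\pi$, and fails at $2\pi$. Write $\Epi(F_n,G)$ for the set of representations with dense image.

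\begin{cor}\label{cor}
For $n\ge3$, the action of $\Aut(F_n)$ on $\Epi(F_n,\SL_2(\BR))$ is ergodic if and only if $n$ is odd.
\end{cor}

\begin{rem}
The failure of ergodicity on $\Epi(F_n,\SL_2(\BR))$ is sometimes quoted without a restriction on $n$. The examples behind it come from orientable surfaces with one boundary component, which have even rank. The corollary shows that this restriction is essential.
\end{rem}

In Section \ref{sec:graphs} we show that a generic nonredundant representation is Schottky or lies in $\cC_n$. We do so by shortening carrier graphs, a method we take from White \cite{Whi}. The outcome resembles the results of Louder \cite{Lou} and Dutra--Weidmann \cite{DW} on generating tuples of Fuchsian groups, but here the image need not be discrete. In Sections \ref{sec:arcs} and \ref{sec:stab} we prove that $\Omega\subset\PS_n$. As in \cite{Min}, primitivity enters through Whitehead's lemma. We also use the gaps of McShane \cite{McS1}, and Thurston's method of comparing a representation with a hyperbolic surface made of geodesic triangles.

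\section{Remarks about surfaces and the circle}\label{sec:prelim}

Write $F=F_n$ and $\BH=\BH^2$. We orient $S^1=\partial\BH$ counterclockwise, and $(a,b)$ is the counterclockwise interval from $a$ to $b$. Let $z\in\tilde G$ be the translation by $1$. For $A,B\in\tilde G$, write $A>B$ if $A(y)>B(y)$ for all $y\in\BR$. For an integer $k$, we have $A>z^k$ if and only if $\rot A>k$. The number $\rot A$ is an integer unless the image of $A$ in $G$ is elliptic. The attracting and repelling points of a hyperbolic element $\rho(a)$ are denoted by $a^+$ and $a^-$.

Let $\Sigma$ be a compact connected oriented surface with $\chi(\Sigma)<0$ and boundary curves $c_1,\dots,c_r$, oriented with $\Sigma$ on their left. For $\rho:\pi_1\Sigma\to G$ put
$$
\tau_\Sigma(\rho)=\sum_i\rot\tilde\rho(c_i).
$$
This is continuous in $\rho$ and independent of the lift. For closed $\Sigma$, let $\tau_\Sigma$ be the Euler number. We use the Milnor--Wood inequality together with its equality case.

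\begin{thm}[\cite{Gol1}, {\cite[Theorems 1, 3, 12]{BIW}}]\label{MW}
We have $\tau_\Sigma(\rho)\le-\chi(\Sigma)$. Equality holds if and only if $\rho$ is the holonomy of a complete hyperbolic structure on the interior of $\Sigma$, compatible with the orientation.
\end{thm}

In the case of equality we call $\rho$ \emph{maximal}. A hyperbolic boundary element $u$ of a maximal representation has its funnel on the right of its axis. The funnel meets $S^1$ in the interval
$$
D_u=(u^-,u^+),
$$
which is the set of points that $u$ moves counterclockwise. A parabolic boundary element moves all points other than its fixed point clockwise.

An \emph{arc} in $S$ always means a simple properly embedded arc that is not parallel to the boundary, taken up to isotopy. Cutting along an arc produces two boundary curves $u,v$, which can be based so that $c=uv$.

\begin{lem}\label{lem:cut}
Let $\rho\in\Omega$, let $\alpha$ be an arc, and write $c=uv$ as above.
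\begin{enumerate}
\item The restriction of $\rho$ to each component of $S\setminus\alpha$ is maximal, and $\rho(u),\rho(v)$ are hyperbolic.
\item If $U,V$ are the lifts of $\rho(u),\rho(v)$ that have fixed points, then $UV=z^{2-2g}\tilde\rho(c)>1$.
\item $D_u\cup D_v=S^1$.
\end{enumerate}
\end{lem}

\begin{proof}
Theorem \ref{MW} for $S\setminus\alpha$ gives $\rot\tilde\rho(u)+\rot\tilde\rho(v)\le2g-2$. The inequality $\tilde\rho(u)>z^{2g-2}\tilde\rho(v)^{-1}$ gives the reverse. So the restrictions are maximal, both translation numbers are integers, and (2) follows.

At a fixed point $y$ of $V$ we have $Uy>y$, so $\rho(u)$ is not the holonomy of a cusp. At a fixed point $y$ of $U$ we have $Vy>y$, so neither is $\rho(v)$. Finally, if $y$ lies over the complement of $D_v$, then $U(Vy)>y\ge Vy$, so $Vy$ lies over $D_u$. Since $v$ preserves the complement of $D_v$, this proves (3).
\end{proof}

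A \emph{spine} of a surface is a deformation retract that is a graph with all valences at least $3$. Each edge is dual to an arc, and the universal cover is a planar tree $T$. A \emph{turn} is a pair of distinct half-edges at a vertex. A \emph{corner} is a turn whose half-edges are consecutive in the cyclic order.

\section{Short graphs}\label{sec:graphs}

Let $\cD$ be the set of representations that are discrete and faithful on every proper free factor. It is invariant. It is also closed, because $n\ge3$ and a limit of discrete faithful representations of a nonabelian free group is discrete and faithful \cite{Jor}. Under a representation in $\cD$, no nontrivial element of a proper free factor fixes a point of $\BH$. In this section we prove:

\begin{prop}\label{prop:class}
Every $\rho\in\cD\setminus\cZ$ is Schottky or belongs to $\cC_n$.
\end{prop}

\subsection{Periodic curves}
Let $\gamma:\BR\to\BH$ be a $C^1$ immersion with $\gamma(s+P)=A\gamma(s)$, where $A\in G$. Lift its unit tangent vector to the universal cover of $T^1\BH$. Let $A_\gamma\in\tilde G$ be the lift of $A$ that carries the value at $s$ to the value at $s+P$. The following is a variant of Hopf's proof of the Umlaufsatz.

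\begin{lem}\label{lem:hopf}
Suppose that $\gamma$ is injective on every closed interval of length $P$. Then $\rot A_\gamma=0$ if $A$ is not elliptic, and $|\rot A_\gamma|<1$ if $A$ is elliptic.
\end{lem}

\begin{proof}
Deform the tangent vector at $\gamma(s)$ through the vectors pointing to $\gamma(s+t)$, for $0<t\le P$. This homotopy is equivariant. So $A_\gamma$ can be computed from the restriction to $\gamma$ of the vector field that points from $x$ to $Ax$. This field is defined away from the fixed point of $A$, if there is one, and is invariant under the one-parameter group through $A$.

If $A$ is not elliptic, deform $\gamma$ equivariantly to an orbit of this group. Then $A_\gamma$ lies on the lifted one-parameter group, and has a fixed point in $\BR$.

If $A$ is elliptic, write $\gamma=(r,\vartheta)$ in polar coordinates about its center, with $\vartheta(s+P)=\vartheta(s)+\omega$. Deforming $\gamma$ to a circle shows that $\rot A_\gamma=\omega/2\pi$. We have $|\omega|\ne2\pi$ since $A\ne1$. Suppose that $\omega>2\pi$; the case $\omega<-2\pi$ is symmetric. For each $s$, the path
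$$
t\mapsto\big(\vartheta(s+t)-\vartheta(s)-2\pi,\ r(s+t)-r(s)\big),\qquad 0\le t\le P,
$$
joins $(-2\pi,0)$ to $(\omega-2\pi,0)$, and it avoids the origin by injectivity. It lies in the closed lower half-plane when $r(s)$ is maximal, and in the closed upper half-plane when $r(s)$ is minimal. These two paths are not homotopic in the punctured plane, a contradiction.
\end{proof}

Suppose that $\tilde\Sigma\to\BH$ is an orientation-preserving $\sigma$-equivariant immersion, and let $\gamma_i$ be the image of a lift of $c_i$. A nowhere vanishing vector field on $\Sigma$ determines a lift $\tilde\sigma$. By the Poincar\'e--Hopf theorem, the tangent to $\partial\Sigma$ makes $\chi(\Sigma)$ turns in total relative to this field. Therefore
\begin{equation}\label{eq:PH}
\tau_\Sigma(\sigma)=-\chi(\Sigma)+\sum_i\rot\big(\sigma(c_i)_{\gamma_i}\big).
\end{equation}

\subsection{Taut graphs}
A \emph{carrier graph} for $\sigma$ is a finite graph $\Gamma$ with an identification $\pi_1\Gamma=F$, together with a $\sigma$-equivariant map $\phi$ from its universal cover $T$ to $\BH$ that is geodesic on edges. Its \emph{length} is the sum, over the edges of $\Gamma$, of the lengths of their images. Vertices of valence $1$ or $2$ can be removed without increasing the length, and we always do so. Consider two operations.

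\begin{itemize}
\item[(i)] Contract a forest of edges of length zero, split vertices into trees, and move the vertices.
\item[(ii)] Take a segment $[x,y]\subset T$ whose projection passes at most twice over each interior point of an edge, and exactly once over an open interval $J$. Delete $J$ and add an edge from $x$ to $y$.
\end{itemize}

In (ii) the new edge stands for a path that crosses $J$ once. So the result is again a carrier graph, and the length changes by $d(\phi x,\phi y)-|J|$. A \emph{move} is an operation (i), possibly preceded by an operation (ii). A carrier graph is \emph{taut} if no move shortens it.

\begin{lem}\label{lem:taut}
A taut carrier graph for $\sigma\in\cD$ is a trivalent spine of an oriented surface $\Sigma$ for which one of the following holds.
\begin{itemize}
\item[(a)] $\Sigma$ has at least two boundary curves, and $\sigma$ is maximal.
\item[(b)] $\Sigma$ has genus $g$ and one boundary curve, and $\tau_\Sigma(\sigma)>2g-2$.
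\item[(c)] $\Sigma$ has one boundary curve $c$, and $\sigma$ induces a discrete faithful representation of the closed surface group $F/\langle\!\langle c\rangle\!\rangle$.
\end{itemize}
\end{lem}

\begin{proof}
An embedded loop in $\Gamma$ is primitive, so it has positive length. Thus the edges of length zero form a forest, which we contract. Two edges that meet at an angle less than $2\pi/3$ can be shortened by splitting off a Steiner point. Hence every vertex is trivalent with angles $2\pi/3$. The cyclic orders induced by $\BH$ define a thickening $\Sigma$ of $\Gamma$, and $\phi$ extends to an equivariant immersion of $\tilde\Sigma$.

Let $L$ be the length of $\Gamma$. A boundary curve runs along a closed edge path of length $P\le2L$, and $P=2L$ only if it is the sole boundary curve. Let $\gamma$ be the image of a lift of this path, parametrized by arclength, and let $A$ be its holonomy.

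We claim that $\gamma$ is injective on every closed interval whose length is at most $P$ and less than $2L$. Otherwise there is a corresponding segment $[x,y]\subset T$ with $x\ne y$ and $\phi x=\phi y$. If its projection covers some open interval exactly once, then (ii) shortens the graph. If not, the projection is zero modulo $2$, so it is a loop. Being shorter than $2L$, this loop misses an interval of $\Gamma$. It therefore represents a nontrivial element of a proper free factor, and that element fixes $\phi x$. This contradicts $\sigma\in\cD$.

Next suppose that $P=2L$ and $\gamma(s)=\gamma(s+P)$ for some $s$. We claim that $A=1$. Apply (ii) to the segment with parameters $[s,s+P-\epsilon]$, taking for $J$ the interval of length $\epsilon$ that it covers only once. The length of the graph is unchanged. At the point $\gamma(s)$, the direction toward $\gamma(s-\epsilon)$ is replaced by its image under $A$, and the other directions are unchanged. If $A\ne1$, this bends an edge or creates an angle less than $2\pi/3$, and then (i) shortens the graph.

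So either $\gamma$ satisfies the injectivity hypothesis of Lemma \ref{lem:hopf}, or it is a simple closed curve and $\Sigma$ has one boundary component. Round the corners of $\gamma$ slightly. This preserves either property, and the result is equivariantly regularly homotopic to the image of the corresponding boundary line of $\tilde\Sigma$.

If there are several boundary curves, each is primitive and hence not elliptic. Lemma \ref{lem:hopf} and \eqref{eq:PH} then give (a). If there is one and $A\ne1$, they give (b). If $A=1$, then $A_\gamma=z^{\pm1}$, so $\tau_\Sigma(\sigma)=2g-1\pm1$. By Theorem \ref{MW} the value is $2g-2$. This is the Euler number of the induced representation of the closed surface group, which gives (c).
\end{proof}

\subsection{Proof of Proposition \ref{prop:class}}
Let $\cO\subset\cD$ be the closure of the orbit of $\rho$ under automorphisms and conjugation.

Suppose that some $\sigma\in\cO$ has a taut graph of type (a). The boundary curves of $\Sigma$ are primitive, so $\tau_\Sigma$ is integer valued on $\cO$. By continuity, all points of $\cO$ near $\sigma$ are maximal. Thus some $\rho\circ\psi$ is maximal, and it is Schottky because $\rho\notin\cZ$. If some $\sigma\in\cO$ has a taut graph of type (b), then $\sigma\in\cC_n$. Since $\cC_n$ is open and invariant, $\rho\in\cC_n$.

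Assume now that all taut graphs over $\cO$ have type (c). We will derive a contradiction.

Fix a finite list of marked trivalent graphs containing every trivalent graph of rank $n$. A \emph{configuration} is a carrier graph from this list for some $\sigma\in\cO$, normalized so that a chosen base vertex maps to a fixed point of $\BH$. Edges of length zero are allowed. Length is a continuous proper function on the space of configurations. Let $L_0$ be its minimum.

Any carrier graph for $\sigma\in\cO$ becomes a configuration after $\sigma$ is replaced by a conjugate of some $\sigma\circ\psi$. Moves have finitely many combinatorial types. So for a graph obtained from a configuration by a move, $\psi$ can be taken from a fixed finite set $\Phi\ni1$. Let $\cW$ be the finite set of boundary words of the thickenings of listed graphs that have one boundary component.

A configuration of length $L_0$ is taut, so it has type (c), with $\ker\sigma=\langle\!\langle c\rangle\!\rangle$ for some $c\in\cW$. Suppose that $c'\in\Phi\cW$ and $|\tr\sigma(c')|=2$. Then $c'\in\ker\sigma$, because all nontrivial elements of $\sigma(F)$ are hyperbolic. Surface groups are Hopfian, so $c$ and $c'$ have the same normal closure. By a theorem of Magnus \cite{Mag}, $c'$ is then conjugate to $c^{\pm1}$.

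By compactness there are therefore $\epsilon,\eta>0$ with the following properties. For a configuration of length less than $L_0+\eta$, call $w\in\Phi\cW$ \emph{small} if $\big||\tr\sigma(w)|-2\big|<\epsilon$. Then some element of $\cW$ is small, and any two small elements are conjugate up to inversion. (Choose $\epsilon$ and $\eta$ to get the second property, then decrease $\eta$ to get the first.) Hence
$$
t=|\tr\sigma(w)|,\qquad w\text{ small},
$$
is a well-defined continuous function on these configurations. It is preserved by shortening moves: if $w\in\cW$ is small after the move, then $\psi(w)\in\Phi\cW$ was small before it.

Choose a configuration of length less than $L_0+\eta$ whose representation is conjugate to some $\rho\circ\psi$. Its value $t_0$ of $t$ is not $2$, since $\rho\notin\cZ$. Among the configurations with $t=t_0$ there is a shortest one. It is taut, so it has type (c), and so $t_0=2$. This is the desired contradiction. \qed

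\section{Short arcs}\label{sec:arcs}

In this section $n=2g\ge4$, $\rho\in\Omega$, and $\rho(c)$ is elliptic. Give the interior $S^\circ$ of $S$ a complete hyperbolic metric of finite area, and regard arcs as geodesics from the cusp to itself. For a cusp $q$ of the universal cover, let $c_q$ be the conjugate of $c$ that fixes $q$, and let $f(q)\in\BH$ be the fixed point of $\rho(c_q)$. Fix the cusp $p$ with $c_p=c$. If an arc $\alpha$ lifts to the geodesic $pq$, put
$$
|\alpha|=d(f(p),f(q)).
$$

\subsection{Finiteness}
Take a base point $*\in\partial S$. Let $\cS\subset F\setminus\langle c\rangle$ be the set of elements represented by simple loops at $*$. By Lemma \ref{lem:cut}, all of them are hyperbolic under every representation in $\Omega$. In particular $|\alpha|>0$ for every arc.

Lift these loops to the universal cover of the compact surface $S$, starting at a fixed lift of $*$. Order $\cS$ by the counterclockwise order of their terminal points. Two loops are \emph{disjoint} if they have representatives meeting only at $*$. The next lemma is essentially due to Honda, Kazez and Mati\'c \cite{HKM}.

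\begin{lem}\label{lem:chain}
Any $a<b$ in $\cS$ are joined by an increasing chain in $\cS$ whose consecutive terms are disjoint.
\end{lem}

\begin{proof}
Use geodesic representatives in a hyperbolic metric with geodesic boundary, and suppose that they cross. Follow the lift of $b$ until it first crosses a lift of $a$. Then follow that lift to its endpoint on the side of the smaller elements. This defines a simple loop $a'$ that is disjoint from $a$ and crosses $b$ fewer times than $a$ does. In particular $a'\ne a$. Since lifts of $a$ do not cross one another, $a<a'<b$. Now apply induction to $a'$ and $b$.
\end{proof}

\begin{prop}\label{prop:finite}
For each $R$, only finitely many arcs satisfy $|\alpha|\le R$.
\end{prop}

\begin{proof}
We first join $\rho$ to a maximal representation by a path in $\Omega$. Take a nonseparating arc $\alpha_0$, so that $F=\pi_1(S\setminus\alpha_0)*\langle t\rangle$, and write $c=uv$. By Lemma \ref{lem:cut}(3), the axes of $u$ and $v$ are at a positive distance $d$, each on the right of the other. Changing only $\rho(t)$, we can translate the axis of $v$ along the common perpendicular so as to increase $d$. If $\ell_u,\ell_v$ are the translation lengths, then in $\SL_2(\BR)$
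$$
\tfrac12\tr(UV)=\cosh\tfrac{\ell_u}2\cosh\tfrac{\ell_v}2-\sinh\tfrac{\ell_u}2\sinh\tfrac{\ell_v}2\cosh d .
$$
This starts in $(-1,1)$ and decreases to $-\infty$. Elements of $\tilde G$ with translation number $0$ have trace at least $2$, so $\rot(UV)$ stays positive. The path therefore stays in $\Omega$. We stop it when $c$ has become hyperbolic, and the representation is then maximal.

Next we show that distinct disjoint loops $a,b\in\cS$ have $a^+\ne b^+$ all along the path. This is clear if $b=a^{-1}$. Otherwise $a$ and $b$ do not commute. If $c$ is not elliptic, the representation is maximal, hence discrete and faithful, and the claim follows. Suppose that $c$ is elliptic. Push $a\cup b$ into the interior of $S$ and remove a regular neighborhood of it. The complementary component containing $\partial S$ is an annulus or contains an arc. In the first case $c\in\langle a,b\rangle$, so $a$ and $b$ have no common fixed point in $S^1$. In the second case the representation is discrete and faithful on $\langle a,b\rangle$ by Lemma \ref{lem:cut}, and the same conclusion holds.

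At the maximal end of the path, all the points $a^+$ lie in the closed interval $S^1\setminus D_c$. Lift them to one lift of that interval, obtaining numbers $\varphi(a)\in\BR$. If $a<b$ are disjoint, the lifts of the paths $aaa\cdots$ and $bbb\cdots$ do not cross, so $\varphi(a)<\varphi(b)$. Now continue the lifts $\varphi(a)$ back along the path to $\rho$. By the preceding paragraph these inequalities persist. By Lemma \ref{lem:chain}, the resulting function $\varphi$ for $\rho$ is strictly increasing on all of $\cS$.

Given an arc $\alpha$, place its initial point at $*$ and slide its terminal point to $*$ in each of the two directions. This gives consecutive elements $a_\alpha<b_\alpha=a_\alpha c^{\pm1}$ of $\cS$. After conjugating by a power of $c$, we may assume that they lie between two fixed elements of $\cS$, independent of $\alpha$. The intervals $(\varphi(a_\alpha),\varphi(b_\alpha))$ are then pairwise disjoint and contained in a bounded set.

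Suppose that infinitely many arcs have $|\alpha|=d(f(p),\rho(a_\alpha)f(p))\le R$. Along a subsequence, $\rho(a_\alpha)$ converges to some $A\in G$, and $a_\alpha^+$ and $b_\alpha^+$ converge to the same point of $S^1$. This point is fixed by $A$ and by $A\rho(c)^{\pm1}$. It is then fixed by the elliptic element $\rho(c)$, which is impossible.
\end{proof}

\subsection{Convergence}
A \emph{ray} is a geodesic issuing from $p$ whose projection to $S^\circ$ is simple and is not an arc. We identify a ray with its other endpoint. Ideal triangulations of $S^\circ$ will be identified with their lifts.

\begin{prop}\label{prop:conv}
Let $r$ be a ray, and let $\cT_k$ be ideal triangulations having edges $pq_k$ with $q_k\to r$. After passing to a subsequence, $f(q_k)$ converges to a point $\xi\in S^1$. The limit is the same for any other such sequence of edges of the $\cT_k$. If $r$ is the attracting point of an element $a\in F$ with $\rho(a)$ hyperbolic, then $\xi=a^+$.
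\end{prop}

\begin{proof}
\emph{Step 1: comparison surfaces.}
Regard $\BH$ as the hyperboloid in $\BR^{2,1}$. Replace each triangle of $\cT_k$, with vertices $p_1,p_2,p_3$, by the triangle in $\BH^5\subset\BR^{2,1}\oplus\BR^3$ with vertices
$$
\big(\sqrt{1+\epsilon^2}\,f(p_i),\ \epsilon e_i\big),\qquad i=1,2,3.
$$
Here $\epsilon>0$ serves only to make the triangles nondegenerate. They glue to a closed hyperbolic surface $X_k$ with a single cone point and area at most $(4g-2)\pi$. Let $\hat X_k$ be the completion of the universal cover of the complement of the cone point. It is a CAT($-1$) space whose vertices are the cusps. Orthogonal projection to $\BH$ extends $f$ to an equivariant $1$-Lipschitz map $f_k:\hat X_k\to\BH$, which takes edges onto geodesic segments.

Choose $\epsilon=\epsilon_k$ so small that $f_k$ shortens each edge by at most $1$. As $\epsilon\to0$, the cone angle tends to the length of a path in the circle of directions at $f(p)$ that joins a direction to its image under $\rho(c)$. So we may also assume that the cone angles have a positive lower bound independent of $k$.

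\smallskip
\emph{Step 2: the diameters of the $X_k$ are bounded.}
All bounds in this step are independent of $k$. The area and cone angle bounds limit the radius of an embedded cone about the vertex. This gives an arc of bounded length in $X_k$.

Suppose that we have a nonempty system of disjoint nonisotopic arcs of bounded length, and that some complementary component $Y$ is not a disc. Since $f_k$ is $1$-Lipschitz, Proposition \ref{prop:finite} leaves finitely many possibilities for the system. So a boundary curve $\gamma$ of $Y$ belongs to a finite list of essential nonperipheral simple closed curves. These are conjugate into $\cS$, so they are hyperbolic under $\rho$. Hence all curves in $Y$ homotopic to $\gamma$ have length at least some fixed $\delta>0$.

If no essential path in $Y$ from $\gamma$ to $\partial Y$ has length at most $2s$, then each level set of the distance from $\gamma$, up to level $s$, contains a curve homotopic to $\gamma$. In that case $Y$ has area at least $\delta s$. So the shortest essential path has bounded length. Sliding its ends along $\partial Y$ to the vertex adds a new arc of bounded length to the system.

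After at most $6g-3$ steps, $X_k$ is cut into discs of bounded perimeter. Such discs have bounded diameter, as $\hat X_k$ is CAT($-1$).

\smallskip
\emph{Step 3: conclusion.}
Consider a Delaunay triangulation of $X_k$, dual to the cut locus of the vertex. Its triangles are inscribed in circles of bounded radius, by Step 2. Their sides are bounded below, by Proposition \ref{prop:finite}. So they belong to a compact family of nondegenerate triangles. Their sides are also bounded above, so by Proposition \ref{prop:finite} we may pass to a subsequence on which the Delaunay triangulation is a fixed $\cT$ up to isotopy.

A geodesic segment of unit length in $\hat X_k$ that misses the vertices crosses a bounded number of edges of $\cT$. Indeed the triangles lie in a compact family, and the segment subtends an angle less than $\pi$ at any vertex.

Let $\beta_1,\beta_2,\dots$ be the edges of $\cT$ crossed by $r$, and let $p_N$ be an endpoint of $\beta_N$. For fixed $N$ and large $k$, the edges $\beta_1,\dots,\beta_N$ separate $p$ from $q_k$. So the edge $pq_k$ of $\hat X_k$ crosses them in order. Applying $f_k$, we find a constant $C$, independent of $N$ and $k$, such that $f(p_N)$ lies within $C$ of the segment $[f(p),f(q_k)]$ and at distance at least $N/C-C$ from $f(p)$.

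It follows that $f(p_N)$ converges to a point $\xi\in S^1$, and that $f(q_k)\to\xi$. The points $p_N$ depend only on $r$ and $\cT$, which gives the second assertion. For the third, note that the sequence $\beta_N$ is eventually shifted by $a$.
\end{proof}

\section{Stability}\label{sec:stab}

In this section we prove:

\begin{prop}\label{prop:stable}
For $n=2g\ge4$, every $\rho\in\Omega$ is primitive stable.
\end{prop}

If $\rho(c)$ is not elliptic, then $\rho$ is maximal. It is then Schottky or the holonomy of a finite area surface with one cusp, and both cases are covered by \cite{Min}. So we assume that $\rho(c)$ is elliptic and keep the notation of Section \ref{sec:arcs}. The group $F$ acts on $S^1$ through $\rho$.

Let $T$ be the universal cover of a spine of $S$. A family of lines in $T$ is \emph{stable} if an equivariant map $T\to\BH$ sends its members to uniform quasi-geodesics. This property does not depend on the spine. A line \emph{avoids} a turn if it takes no translate of it.

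\subsection{Ping-pong}
Let $h$ be a half-edge of $T$ at a vertex $x$, let $\bar h$ be the opposite half-edge, at $x'$, and let $\alpha$ be the dual arc. Let $h_1,\dots,h_m$ be the other half-edges at $x$, in counterclockwise order after $h$.

Deleting all translates of the edge of $h$ cuts $T$ into subtrees, which we call \emph{tiles}. They correspond to the lifts of the components of $S\setminus\alpha$. Each side of an edge of a tile lies on a boundary line of that tile, oriented with the tile on its left. One boundary line passes $x$ at the place where $h$ was attached, and another passes $x'$ where $\bar h$ was attached. Let $u$ and $v$ be the elements of $F$ that move these two lines forward by one period. Then $uv$ is conjugate to $c$, and Lemma \ref{lem:cut} applies.

Choose $y\in D_u$ and $y'\in D_v$. Label by $y$ all the sides in the period of the first line that ends at $x$. Label by $y'$ all the sides in the period of the second line that ends at $x'$. Extend the labels equivariantly. For a half-edge $h'$ of a tile, let $I(h')$ be the interval from the label on its right to the label on its left. Put
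$$
I(\bar h)=(y',vy'),\qquad I(h)=(vy',y'),
$$
and extend equivariantly. Opposite half-edges have complementary intervals.

By Lemma \ref{lem:cut}, each component of $S\setminus\alpha$ is a hyperbolic surface with funnels. Each label lies in the funnel interval of its own boundary line, and the labels along a line occur in order. So if we count $(y,uy)$ in place of $I(h)$, and likewise for translates, the intervals at any vertex partition the circle in the cyclic order of the half-edges. In particular
$$
I(h_i)=(y_{i-1},y_i),\qquad\text{with } y_0=uy\text{ and } y_m=y .
$$

\begin{lem}\label{lem:pp}
Let $M\subset\{1,\dots,m\}$, and suppose that $[y_{i-1},y_i]\subset(y',vy')$ for all $i\in M$. Then the lines that avoid the turns $\{h,h_i\}$, $i\notin M$, form a stable family.
\end{lem}

\begin{proof}
Replace the label $y$ by distinct nearby points, one for each side in the period, increasing along the line. Do the same for $y'$. Shrink $I(\bar h)$ slightly so that it lies strictly between its two neighbors, and let $I(h)$ be its complement. Now the two intervals of each permitted turn have disjoint closures. For the turns containing $h$, this is the hypothesis.

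Along a permitted line, the intervals of the forward half-edges are thus strictly nested. The geodesics spanning them separate one another in order. Consecutive ones are a definite distance apart, since there are finitely many orbits of turns. The image of each edge lies within a bounded distance of its geodesic. So the image of the line makes uniform linear progress.
\end{proof}

\begin{lem}\label{lem:two}
The lines that avoid both corners $\{h,h_1\}$ and $\{h,h_m\}$ form a stable family.
\end{lem}

\begin{proof}
If $m=2$, apply Lemma \ref{lem:pp} with $M=\emptyset$. Otherwise fix $y\in D_u$. We need a point $y'\in D_v$ with $[y_1,y_{m-1}]\subset(y',vy')$.

Let $K=S^1\setminus D_u$. This is a compact subinterval of $D_v$, and we use the linear order of $D_v$. For any $y'$, the labels $y_1$ and $y_{m-1}$ lie in funnel intervals of the tile of $x$ other than $D_u$. Hence they lie in $K$.

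The path from $x$ to $u^{-1}x$ begins with $h_m$ and ends with the half-edge opposite to $u^{-1}h_1$. Intervals are nested along this path, so $u^{-1}y_1$ lies in the closure of $I(h_m)$. Thus $y_{m-1}\le u^{-1}y_1$. Since $V>U^{-1}$, we get
\begin{equation}\label{eq:wander}
y_1\le y_{m-1}\le u^{-1}y_1<vy_1 .
\end{equation}

The map $y'\mapsto y_1$ is continuous from $D_v$ to $K$. It therefore has a least fixed point, and $y'<y_1$ to the left of that point. At the fixed point, \eqref{eq:wander} gives $y_{m-1}<vy'$. So any slightly smaller $y'$ has the required property.
\end{proof}

\begin{lem}\label{lem:ray}
For every ray $r$, the geodesics of $S^\circ$ that do not cross $r$ and have no end in the cusp form a stable family.
\end{lem}

\begin{proof}
Suppose that $r$ starts in a triangle $pqq'$ of an ideal triangulation. In the dual spine, let $x$ be the vertex of this triangle. Let $h,h_1,h_2$ be dual to $pq$, $pq'$, $qq'$ respectively. Reversing the orientations of both $S$ and $\BH$ if necessary, we may assume that these are in counterclockwise order. A line taking the corner $\{h,h_1\}$ crosses $r$. So it suffices to verify Lemma \ref{lem:pp} with $M=\{2\}$, for a suitable triangulation.

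Follow the boundary line of $T$ that belongs to $p$. It passes in turn the corners $v^{-1}\{h_2,h\}$, $\{h,h_1\}$ and $u\{h_2,h\}$. Hence $c=uv$ and $vp=q=u^{-1}p$. If we take $y=vy'$, then all the sides in one period of this boundary line have the label $y'$. Consequently $y_1=v'y'$, where $v'\in F$ is independent of $y'$ and $v'p=q'$. We claim that it suffices to find $y'\in S^1$ with
\begin{equation}\label{eq:goal}
vy',\ v'y'\in(y',cy').
\end{equation}

Indeed, lift $y'$ to $\BR$. Both $U$ and $V$ move points by less than $1$, and $y'<UVy'<y'+1$. So the condition on $y=vy'$ means that $y'<Vy'<UVy'$. Thus $y'\in D_v$ and $y\in D_u$, and the labels are defined. The labels $uy,y_1,y$ are in counterclockwise order, and $uy=cy'$. So \eqref{eq:goal} gives $y_1\in(y',y)$. After decreasing $y$ slightly, we have $[y_1,y]\subset(y',vy')$, which proves the claim.

We now use McShane's description of the simple geodesics from a cusp \cite[Theorem 4]{McS1}. Either arcs accumulate on $r$ from both sides, or they accumulate from one side only. In the latter case the nearest simple geodesic on the other side is an arc $\alpha$, and $r$ spirals onto the adjacent boundary curve of $S\setminus\alpha$.

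By Lemma \ref{lem:chain}, between any two arcs on opposite sides of $r$ there are disjoint arcs on opposite sides of $r$. Complete these to a triangulation. We obtain triangles $pq_kq'_k$ as above with $q'_k\to r$, and with either $q_k\to r$, or $pq_k$ constantly equal to the lift of $\alpha$. By Proposition \ref{prop:conv} we may assume that $v'_kf(p)=f(q'_k)\to\xi\in S^1$. After passing to a further subsequence, $v'_ky'\to\xi$ for all but one point $y'\in S^1$.

If $q_k\to r$, then in the same way $v_ky'\to\xi$ for all but one $y'$. Any $y'$ with $\xi\in(y',cy')$, other than the two exceptional points, satisfies \eqref{eq:goal} for large $k$.

If $q_k$ is constant, then so are $u$ and $v$. The ray $r$ is the attracting point of $u^{-1}$, so $\xi=u^-\in D_v$. Take $y$ slightly counterclockwise from $u^-$, and put $y'=v^{-1}y$. The points $y',\xi,y,uy$ then occur in this order. Choosing $y$ so that $y'$ is not the exceptional point, we again get \eqref{eq:goal} for large $k$.
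\end{proof}

\subsection{Proof of Proposition \ref{prop:stable}}
A spine with one vertex determines a basis of $F$. The \emph{Whitehead graph} of $w\in F$ has the half-edges as its vertices, and the turns taken by the axis of $w$ as its edges. Whitehead's lemma \cite{Whd} says that for primitive $w$ this graph is disconnected or has a cut vertex.

Suppose that there are primitive elements $w_k$ whose quasi-geodesic constants tend to infinity. Pass to a subsequence so that the sets of axes of the conjugates of $w_k$ converge, in the Chabauty topology, to a closed invariant set $\Lambda$ of lines. The lines through a given turn of a tree $T$ form a compact open set. So in any given spine, $w_k$ takes the same turns as $\Lambda$ for all large $k$.

Lemma \ref{lem:two} and the proof of Lemma \ref{lem:ray} describe stable families by the turns they avoid. It therefore suffices to show that $\Lambda$ is contained in one of those families.

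The corners of a one-vertex spine form a cycle through all the half-edges, so by Whitehead's lemma $\Lambda$ does not take them all. Hence $\Lambda$ is realized by geodesics in a compact part of $S^\circ$. If $\Lambda$ does not cross some ray, Lemma \ref{lem:ray} applies. If it does not cross some arc, Lemma \ref{lem:two} applies to an edge dual to that arc. We may thus assume that \emph{$\Lambda$ crosses every ray and every arc}.

Fix a one-vertex spine $\Gamma_0$. Call an arc $\beta$ \emph{narrow} if all the lines of $\Lambda$ that cross a given lift of $\beta$ also cross one common lift of an arc dual to $\Gamma_0$. These lines then all meet a set of uniformly bounded diameter.

We claim that there are only finitely many narrow arcs. Otherwise take a sequence of distinct narrow arcs $\beta_k$. Their lengths outside a fixed neighborhood of the cusp tend to infinity. Along a subsequence, each of their two ends converges to a simple geodesic from the cusp, and $\Lambda$ crosses both limits. So a lift of $\beta_k$ is crossed by two lines of $\Lambda$, at angles bounded below, at points whose distance tends to infinity. The distance between these two lines tends to infinity as well, which contradicts narrowness.

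There are thus finitely many one-vertex spines all of whose dual arcs are narrow, and $\Gamma_0$ is one of them. Choose $w=w_k$ that takes the same turns as $\Lambda$ in all of them. Among these spines, let $\Gamma$ minimize the cyclically reduced length of $w$.

The Whitehead graph of $w$ in $\Gamma$ has no isolated vertex, since $\Lambda$ crosses every arc. By Whitehead's lemma there are a half-edge $e$ and a partition of the remaining half-edges into nonempty sets $B,B'$ such that no turn of $w$ joins $B$ to $B'$. Read the half-edges in cyclic order, starting after $e$. They fall into maximal runs that lie alternately in $B$ and in $B'$.

Suppose that there are exactly two runs, and say that the opposite half-edge $\bar e$ lies in $B'$. The half-edges correspond to the sides of the polygon obtained by cutting $S^\circ$ along the dual arcs. Let $\beta$ be the diagonal that separates $B'$ from $B\cup\{e\}$. It separates $e$ from $\bar e$, so replacing the arc dual to $e$ by $\beta$ gives another one-vertex spine. Every line of $\Lambda$ that crosses $\beta$ in this polygon also crosses the side $e$. So $\beta$ is narrow.

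Moreover, some turn of $w$ joins $e$ to $B$. Otherwise $\Lambda$ would not cross the arc that cuts off $B$. Hence $w$ crosses $\beta$ fewer times than it crosses the arc dual to $e$. This contradicts the choice of $\Gamma$.

So there are at least three runs. If the second run consists of a single half-edge, call it $h$. Otherwise split the vertex by pulling the second run away along a new edge, and let $h$ be the half-edge of this edge at the old vertex. The two neighbors of $h$ belong to the first and third runs. No turn of $\Lambda$ joins these to the second run. So $\Lambda$ avoids both corners at $h$, and Lemma \ref{lem:two} completes the proof. \qed

\section{Proofs of the main results}

We use the following facts from \cite[\S3]{Min}. The set $\PS_n$ is invariant and contains the Schottky representations. A primitive stable representation is Schottky on every proper free factor. For each $C$, only finitely many outer automorphisms multiply the cyclically reduced length of every primitive element by at most $C$.

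\begin{proof}[Proof of Theorem \ref{thm1}]
Let $\rho\notin\cZ$. If $\rho\in\cD$, then $\rho$ is primitive stable by Propositions \ref{prop:class} and \ref{prop:stable}. Suppose that $\rho\notin\cD$. Since $\rho$ is faithful, it is nondiscrete on some free factor $A$ of rank $n-1\ge2$. The Lie algebra of $\overline{\rho(A)}$ is nonzero and is normalized by a nonabelian free group. Nonzero proper subalgebras of $\mathfrak{sl}_2(\BR)$ have virtually solvable normalizers. So $\rho(A)$ is dense, and $\rho$ is redundant.

The complement of $\PS_n$ therefore agrees with $\cR_n$ up to a null set. The action on $\cR_n$ is ergodic by \cite[Theorem 2.1]{GM}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
One direction is Proposition \ref{prop:stable}. Conversely, let $\rho\in\PS_n\subset\cD$. The translation length of $\rho(w)$ is at least a constant times the cyclically reduced length of $w$, for all primitive $w$. So, given a compact set of representations, only finitely many outer automorphisms $\psi$ have a conjugate of $\rho\circ\psi$ in it. The conjugacy classes of these nonelementary representations are closed. It follows that $\rho$ itself has a shortest carrier graph, and we apply Lemma \ref{lem:taut}.

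In case (a) the boundary curves are primitive, hence hyperbolic, and $\rho$ is Schottky. In case (b), $\rho\in\cC_n$. In case (c) the conjugacy class of $\rho$ is fixed by the infinite point-pushing subgroup of $\Out(F_n)$, which contradicts the finiteness above.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
For odd $n$, all primitive stable representations are discrete by Theorem \ref{thm2}. So $\Epi(F_n,G)=\cR_n$ up to a null set, by Theorem \ref{thm1}, and the action is ergodic.

For even $n$, the representations in $\Omega$ with $\rho(c)$ elliptic form a nonempty open set. Those outside $\cZ$ are faithful and nondiscrete, hence dense. So $\Epi(F_n,G)$ contains the two disjoint invariant sets $\cR_n$ and $\PS_n\cap\Epi(F_n,G)$, both of positive measure.
\end{proof}

\section{Some related problems}

\subsection{The complex case}
Both halves of our argument rely on the orientation of the plane. It gives a short carrier graph its thickening, and it gives the circle its order. We do not know how to replace it in $\BH^3$, even for the following weak form of Lubotzky's conjecture.

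\begin{prob}
Is $\cR_n\cup\PS_n$ dense in $\Hom(F_n,\SL_2(\BC))$ for $n\ge3$?
\end{prob}

\subsection{The exceptional set}
Theorem \ref{thm1} needs an exceptional set. For example, a lattice with at least two cusps gives a representation that is neither redundant nor primitive stable, and so does case (c) of Lemma \ref{lem:taut}.

\begin{prob}
Is $\cD$ the union of the discrete faithful representations and, for even $n$, the translates of $\overline\Omega$?
\end{prob}

\end{document}
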